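\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{introth}{Theorem}
\renewcommand{\theintroth}{\Alph{introth}}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
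\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Irrationality of Siegel modular varieties]{The degree of irrationality of Siegel modular varieties with level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every genus, the degree of irrationality of a complex Siegel modular variety is bounded below by a constant times its volume, provided the level is prime to a fixed large prime. For arbitrary levels we lose a power of the logarithm of the level. In particular, the degree of irrationality of $\A_{g,N}$ has the exact order of magnitude $N^{2g^2+g}$ when $N$ is a prime power. This extends the linear gonality bound for modular curves. The proof takes place in characteristic $p$, and uses a Hecke correspondence at $p$ which vanishes along the Ekedahl-Oort stratum of codimension one.
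\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

In this paper we use the reduction modulo $p$ of Siegel modular varieties to answer a question on their complex birational geometry: how far are they from being rational as the level grows?

The \emph{degree of irrationality} $\irr(Y)$ of a variety $Y$ is the least degree of a dominant rational map $Y\dashrightarrow\PP^{\dim Y}$, see \cite{BDELU,CM}. For a cover $Y'\to Y$ of degree $n$ one has $\irr(Y')\le n\cdot\irr(Y)$. For congruence covers of the modular curve, Zograf \cite{Zo} and Abramovich \cite{Ab} showed that this trivial bound has the right order of magnitude. They combine Selberg's spectral gap with the Li-Yau inequality, which is a tool for Riemann surfaces; see also \cite{EHK}. In higher dimension, Brunebarbe \cite{Br} proved that the minimal gonality of a curve in $\A_{g,N}$, and hence $\irr(\A_{g,N})$, tends to infinity with $N$. As far as we know, no lower bound of the order of the index has been published for any $g\geq2$.

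We fix some notation. Let $g\ge2$ and $d=g(g+1)/2$. Let $\Gamma\subset\Sp_{2g}(\Q)$ be a subgroup which contains the principal congruence subgroup $\Gamma(N)$, $N\ge 3$, with finite index. Let $\A_\Gamma$ be the quotient of the Siegel upper half space by $\Gamma$, and write $\A_{g,N}=\A_{\Gamma(N)}$. Put
\[\vol(\Gamma)=\frac{|\Sp_{2g}(\Z/N)|}{[\Gamma:\Gamma(N)]}.\]
This is the index of $\Gamma$ when $\Gamma\subset\Sp_{2g}(\Z)$. A variety is \emph{ruled} if it is birational to a product with $\PP^1$.

\begin{introth}[Theorem \ref{T:zero}]\label{A}
There is a constant $C=C(g)$ with the following property. Let $p>C$ be a prime not dividing $N$. Then every dominant rational map from $\A_\Gamma$ to a ruled variety of dimension $d$ has degree at least $p^{-C}\vol(\Gamma)$. In particular,
\[\irr(\A_\Gamma)\ \ge\ p^{-C}\vol(\Gamma).\]
\end{introth}

Here are some consequences, with implied constants depending only on $g$ (see \ref{examples}).
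\begin{itemize}
\item If $N$ is a prime power, then $\irr(\A_{g,N})\asymp N^{2g^2+g}$.
\item For all $N$ and $\Gamma$, we have $\irr(\A_\Gamma)\gg\vol(\Gamma)/(\log N)^C$.
\item For Iwahori level structure at a prime $\ell$, we have $\irr(\A_\Gamma)\asymp\ell^{g^2}$.
\end{itemize}

Theorem \ref{A} follows by specialization from a statement on the special fiber. Let $k$ be an algebraically closed field of characteristic $p$, with $p>C$ and $p\nmid N$, and let $X$ be the reduction of $\A_{g,N}$ over $k$.

\begin{introth}[Theorem \ref{T:p}]\label{B}
Let $Y\dashrightarrow X$ be dominant, generically finite and separable. Then every dominant rational map from $Y$ to a ruled variety of dimension $d$, separable or not, has degree at least $p^{-C}|\Sp_{2g}(\Z/N)|$.
\end{introth}

To explain the proof, we first consider a non-constant function $f$ on a modular curve. After a twist, the supersingular points are rational over $\F_{p^2}$. So $f\circ\mathrm{Fr}^2-f$ is divisible by the Hasse invariant, and $f$ must have large degree. This is a form of Ogg's argument \cite{Og,Po}.

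In higher dimension we use the geometry of the non-ordinary divisor $H\subset X$. It is the closure of the stratum of codimension one in the EKOR stratification at hyperspecial level, for which we refer to Shen-Yu-Zhang \cite{SYZ}. Frobenius no longer fixes $H$ pointwise. However, there is a Hecke correspondence $T$ at $p$ such that $\mathrm{Fr}^2-T$ restricts to zero on $H$, as a correspondence with coefficients in $\F_p$. The argument then has three steps.
\begin{enumerate}
\item We apply $\mathrm{Fr}^2-T$ to the general member of a family of subvarieties covering $X$. The resulting cycle carries a residue map which is defined on top forms with a pole along $H$ (Proposition \ref{P:residue}).
\item The class of $H$ is $p-1$ times the Hodge class. We deduce that no component of this cycle is cut out by modular forms of small weight vanishing on the whole cycle (Proposition \ref{P:obstruction}).
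\item If a modular form of small weight vanishes to high order along the cycle, then either such equations exist, or the form vanishes to high order along a family of larger subvarieties (Proposition \ref{P:alternative}).
\end{enumerate}
An induction on the codimension then bounds the vanishing order of modular forms along the general fiber of a map to a ruled variety. A dimension count gives Theorem \ref{B}.

Several ideas are borrowed. The use of traces of top forms is standard in this subject, see \cite{BDELU}. The specialization of maps to ruled varieties is due to Chen-Stapleton \cite{CSt}. Step (3) is modelled on Angehrn-Siu \cite{AS}. It uses differentiation along parameters as in Ein-K\"uchle-Lazarsfeld \cite{EKL}, Jacobian determinants as in Kohn's algorithm \cite{Ko}, and the Frobenius roots of \cite{BMS}. In step (2), Kodaira vanishing is replaced by the Cartier operator, as in \cite{MS}.

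Two questions remain open. We do not remove the factor $(\log N)^C$ for levels divisible by many primes. Also, over $\C$ we bound the gonality of a covering family of curves only when its degree over $\A_{g,N}$ is prime to $p$. So we do not determine the covering gonality.

The paper is organized as follows. Section \ref{S1} collects facts on the special fiber, the divisor $H$ and the Igusa tower. Section \ref{S2} carries out step (3), and section \ref{S3} steps (1) and (2). In section \ref{S4} we prove the main theorems and discuss parahoric levels.

\section{Recollections on Siegel modular varieties in characteristic $p$}\label{S1}

\subsection{Compactifications and modular forms}

Let $k$ be algebraically closed of characteristic $p$, and let $N\ge3$ be prime to $p$. Let $X$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. We use the following facts from \cite[Chapters IV, V]{FC}.

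The variety $X$ is smooth and irreducible of dimension $d$. It has a smooth projective toroidal compactification $\ov X$, with a morphism $\pi:\ov X\to X^*$ to the minimal compactification. The Hodge line bundle $\omega$ on $\ov X$ is the pullback of an ample line bundle on $X^*$. Sections of $\omega^m$ over $X$ extend to $\ov X$ and $X^*$ (Koecher's principle). The canonical bundle $K$ of $\ov X$ restricts to $\omega^{g+1}$ on $X$. Finally,
\[(\omega^d)=v_g\,|\Sp_{2g}(\Z/N)|,\]
where $v_g>0$ depends only on $g$.

Fix Siegel modular forms $\theta_0,\dots,\theta_d$ over $\Z$, of level one and of a common weight $w$, such that the $x_i=\theta_i/\theta_0$ are algebraically independent. \emph{From now on $p$ is larger than a constant depending only on $g$.} In particular we may assume that $p>d$, and that $dx=dx_1\wedge\dots\wedge dx_d$ is a well defined non-zero rational form modulo $p$. The latter condition does not involve $N$, as $X$ is \'etale over the moduli stack of level one. Put
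\[L=\dv(\theta_0)\subset\ov X,\qquad R_m=H^0(\ov X,mL)\subset k(X).\]

If $q$ is a power of $p$, every $r\in k(X)$ is uniquely of the form $r=\sum_\alpha x^\alpha r_\alpha^q$, where $\alpha$ runs over $\{0,\dots,q-1\}^d$.

\begin{lemma}\label{L:root}
There are an integer $w_0$ depending only on $g$, and an element $\eta\in k(X)^\times$, such that $\eta\, r_\alpha\in R_{\lfloor m/q\rfloor+w_0}$ for all $q,m,\alpha$ and all $r\in R_m$.
\end{lemma}

\begin{proof}
The form $dx$ has poles bounded by $2dL$. Put $m'=\lfloor m/q\rfloor+3d+1$. Then the form $r\prod_i x_i^{q-1-\alpha_i}dx$ has poles bounded by $qm'L$. Its image under the $q^{-1}$-linear Cartier operator is $r_\alpha\,dx$, which therefore has poles bounded by $m'L$.

On $X$ the divisor $Z=\dv(dx)+2dL$ is effective, and $wZ\sim(g+1+2dw)L$. Choose $\eta$ with divisor $wZ-(g+1+2dw)L$ on $X$. Since $\dv(r_\alpha)\ge-m'L-Z$ on $X$, the lemma follows from Koecher's principle.
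\end{proof}

\subsection{The non-ordinary divisor}

Let $h\in H^0(\ov X,\omega^{p-1})$ be the Hasse invariant and let $H$ be its divisor. Thus $wH\sim(p-1)L$.

\begin{lemma}\label{L:local}
At every closed point of $\ov X$ there are formal coordinates, consisting of the entries of a symmetric $a\times a$ matrix $M$ (for some $a\geq 0$) and some further variables, in which $H$ has the equation $\det M=0$. In particular $H$ is reduced. Its generic points lie in $X$ and have $p$-rank $g-1$.
\end{lemma}

\begin{proof}
Let $x\in X$. Let $\mathcal E,\mathcal D\subset H^1_{\rm dR}$ be the Hodge and the conjugate Lagrangian subbundles. Then $H$ is the degeneracy divisor of $\mathcal E\to H^1_{\rm dR}/\mathcal D$. Choose a common Lagrangian complement near $x$. Then $\mathcal E$ is the graph of a symmetric form on $\mathcal D$. Split off its non-degenerate part. There remains a form $M$ which vanishes at $x$, of size $a=\dim(\mathcal E_x\cap\mathcal D_x)$. Since $\mathcal D$ is horizontal, the differential of $M$ at $x$ is the Kodaira-Spencer isomorphism followed by restriction of symmetric forms to $\mathcal E_x\cap\mathcal D_x$. It is surjective, as required.

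Now let $x$ be a boundary point of toric rank $r$. Its complete local ring is a power series ring over the universal deformation ring of the abelian part, which has dimension $g-r$. The formal semi-abelian scheme is an extension of the universal deformation by a torus \cite[Chapter IV]{FC}. So $h$ is a unit times the Hasse invariant in genus $g-r$, and the first case applies. This also shows that $H$ contains no boundary divisor. Lastly, the locus of $p$-rank $\le g-2$ has codimension two in $X$ \cite{NO}.
\end{proof}

\begin{lemma}\label{L:canonical}
Let $\phi:Y\to\ov X$ be a dominant morphism from a smooth variety of dimension $d$. Let $E\subset Y$ be a prime divisor which does not dominate a component of $H$. Then local sections of $K(H)$ pull back to forms which are regular along $E$.
\end{lemma}

\begin{proof}
Complete at a general closed point of $E$, and use the coordinates $(M,y)$ of Lemma \ref{L:local} at its image. We may assume $a\ge1$. Let $v$ be the valuation along $E$. Since $p$ is odd, the minimal valuation of an entry of $M$ is attained by $M(e,e)$ for some $e\in k^a$. Splitting off such vectors successively, we get after a constant change of basis
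\[M={}^t\!S\,\mathrm{diag}(t_1,\dots,t_a)\,S,\qquad 0\le v(t_1)\le\dots\le v(t_a),\]
where $S$ is upper unitriangular and $v$-integral. Computing the Jacobian of this factorization gives
\[\frac{dM\wedge dy}{\det M}=\pm\prod_{i=1}^a t_i^{a-i}\cdot\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_a}{t_a}\wedge dS\wedge dy.\]
A logarithmic form has at most a simple pole. So if this form has a pole along $E$, then $t_1,\dots,t_{a-1}$ are units, $t_a$ is not, and the $d-1$ functions $t_1,\dots,t_{a-1},S_{ij},y_l$ have independent differentials on $E$. These are rational functions of the coordinates whose denominators are units. Hence $\phi(E)$ lies in $H$ and has dimension $d-1$, contrary to the assumption.
\end{proof}

\subsection{The Igusa tower}\label{igusa}

Let $A$ be the universal abelian scheme over $X^{\rm ord}=X\smallsetminus H$. Let $\Lambda$ be the Tate module of the \'etale quotient of $A[p^\infty]$. The trivializations $\Lambda\simeq\Z_p^g$ form a pro-\'etale $\GL_g(\Z_p)$-torsor, which is irreducible \cite[V.7]{FC}. Let $\J$ be its function field, viewed inside a separable closure $F$ of $k(X)$.

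Let $\Lambda'\subset\Lambda$ be a sublattice. Pull back the connected-\'etale sequence of $A[p^\infty]$ along $\Lambda'\otimes\Q_p/\Z_p\to\Lambda\otimes\Q_p/\Z_p$, and push it out along the dual map. This gives a principally polarized abelian scheme $A'$ with level $N$ structure, and a $p$-power quasi-isogeny $A'\to A$ which respects the polarizations and induces the inclusion $\Lambda'\subset\Lambda$.

In this way the integral matrices in $\GL_g(\Q_p)$ act on $\J$ by $k$-embeddings. The action extends to a smooth action of $\GL_g(\Q_p)$ on the perfection $\J^{pf}$, see \cite[\S4.3]{CS}. The Serre-Tate pairing $\mathbf q$ of $A'$ is the restriction to $\Lambda'$ of that of $A$. By \cite{Ka}, the forms $d\log\mathbf q(u,v)$ give an isomorphism
\[\Sym^2(\F_p^g)\otimes\J\simeq\Omega^1_{\J/k}.\]
An integral matrix $\gamma$ takes $d\log\mathbf q(u,v)$ to $d\log\mathbf q(\gamma u,\gamma v)$.

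\begin{lemma}\label{L:fixed}
Let $f\in\J^{pf}$ be fixed by some $\gamma\in\GL_g(\Q_p)$ with $\det\gamma\notin\Z_p^\times$. Then $f\in k$.
\end{lemma}

\begin{proof}
Suppose not. Replacing $f$ by $f^{p^j}$ for some $j\in\Z$, we may assume that $f\in\J$ and $df\ne0$. The stabilizer $S$ of $f$ is open. By \cite{Pr}, the group $S^1=S\cap\SL_g(\Q_p)$ is either compact or equal to $\SL_g(\Q_p)$.

In the first case, $\gamma$ permutes the homothety classes of $S^1$-stable lattices, which form a non-empty finite set. So a power of $\gamma$ lies in $p^\Z S$. By the condition on the determinant, $S$ contains a scalar $p^j$ with $j>0$. This scalar acts by zero on differentials. Thus $df=0$, a contradiction.

In the second case, $f$ is fixed by $\mathrm{diag}(p^{-1},p,1,\dots,1)$. So $\mathrm{diag}(1,p^2,p,\dots,p)$ acts on $f$ as the scalar $p$ does, and it kills $df$. This means that the coefficient of $d\log\mathbf q(e_1,e_1)$ in $df$ is zero. The same holds in every basis of $\Z_p^g$. Thus $df$, viewed as a quadratic form, vanishes on all $\F_p$-rational vectors. Again $df=0$.
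\end{proof}

\subsubsection{}
Let $U\subset\F_p^g$ be a subspace of dimension $0$ or $1$, and let $\Lambda_U\subset\Z_p^g$ be its preimage. Applying the above construction at the generic point gives an abelian variety $A_U$ and a point
\[x_U\in X(\J)\subset X(F)\]
lying over the generic point of $X$. The point $x_0$ is a twist of the square of Frobenius. The other $\nu=(p^g-1)/(p-1)$ points are the sheets of the correspondence $T$ of the introduction.

Let $k_U\subset F$ be the field of definition of $U$ over $k(X)$. By Serre-Tate theory, the degree of $k_U$ over $x_U^*k(X)$ is $p^{g^2+g}$ if $U=0$, and $\nu p^{g^2-1}$ otherwise. In both cases it is at most $p^{g^2+g}$.

\begin{lemma}\label{L:special}
Let $O\subset\ov F$ be a valuation ring lying over a generic point of $H$, with valuation normalized by $v(h)=1$. Then $x_U\in X(O)$, and its reduction $\bar x_U$ has the following properties.
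\begin{enumerate}
\item There is a line $U_0$ such that $\bar x_U$ depends only on the image of $U$ in $\F_p^g/U_0$.
\item The point $\bar x_U$ lies over a generic point of $H$, and $v(h(x_U))\le p^{g^2+g}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Being isogenous to $A$, the variety $A_U$ has good reduction, and the quasi-isogeny specializes. The $p$-divisible group of $\bar A$ has an \'etale part and a multiplicative part of height $g-1$, and a local-local part of height $2$. A principally polarized abelian variety with a polarized $p$-power quasi-isogeny to $\bar A$ is determined by its \'etale Tate module. Indeed, the multiplicative part is dual to the \'etale part, and the isocrystal of the local-local part has only one self-dual Dieudonn\'e lattice.

The reduction map on \'etale Tate modules is surjective and functorial. So the \'etale Tate module of $\bar A_U$ is the image of $\Lambda_U$ under a fixed surjection $\Z_p^g\to\Z_p^{g-1}$. This proves (1).

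The same description shows that $\bar A$ and $\bar A_U$ are defined over the same algebraically closed subfields. So $\bar x_U$ lies over a point of $H$ of dimension $d-1$. As $H$ is reduced, $v(h(x_U))$ is at most the ramification index of $k_U$ over $x_U^*k(X)$. This proves (2).
\end{proof}

\section{Vanishing of modular forms along moving subvarieties}\label{S2}

\subsection{Branches}

Let $\kappa/k$ be a finitely generated field of transcendence degree $c$, with $1\le c\le d$. Choose a separating transcendence basis $b_1,\dots,b_c$.

\begin{definition}
A \emph{branch of codimension $c$} is a maximal ideal $V$ of $k(X)\otimes_k\kappa$ whose residue field $k(V)$ is finite and separable over $k(X)$.
\end{definition}

We view $V$ as a point of $X_\kappa$. If $B$ is a smooth variety with function field $\kappa$, then the closure $\V\subset\ov X\times B$ of $V$ dominates $B$ and is generically \'etale over $\ov X$. So a branch is a family of subvarieties of codimension $c$ which covers $X$ separably.

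The local ring at $V$ is regular, with completion $k(V)[[b-b(V)]]$. Hence the order of vanishing $\ord_V$ is detected by the Hasse derivatives $\partial^{(\beta)}$ with respect to $b$. We say that the elements of $R_m\otimes\kappa$ have \emph{weight} $\le m$. The operators $\partial^{(\beta)}$ do not increase the weight.

For a finite set $W$ of branches with the same $\kappa$, put
\[\lambda(W)=\inf\Big\{\frac m\mu\ \Big|\ \text{there is }0\ne s\in R_m\otimes\kappa\text{ with }\ord_Vs\ge\mu\text{ for all }V\in W\Big\}.\]

\begin{lemma}\label{L:count}
If $c=d$, then $\lambda(V)^d\le[k(V):\kappa]/(L^d)$.
\end{lemma}

\begin{proof}
Vanishing to order $\mu$ at $V$ imposes at most $[k(V):\kappa]\binom{\mu+d-1}{d}$ conditions over $\kappa$, while $\dim R_m\sim(L^d)m^d/d!$.
\end{proof}

\subsection{Equations of bounded weight}

\begin{proposition}\label{P:alternative}
There is a constant $w_1$, depending only on $g$, with the following property. Let $W$ be a non-empty finite set of branches of codimension $c$. Let $0\ne s\in R_m\otimes\kappa$ vanish to order $\ge\mu$ at every point of $W$, where $\mu\ge\max(m,1)$. Then one of the following holds.
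\begin{enumerate}
\item There are $f_1,\dots,f_c\in R_{w_1}\otimes\kappa$ which vanish at every point of $W$, and which generate the maximal ideal at some point of $W$.
\item Over some algebraically closed extension of $k$, there is a branch $V'$ of codimension $j$, with $1\le j<c$, such that $\lambda(V')\le2m/\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (2) fails. In this proof, ``bounded'' means bounded in terms of $g$ alone. We construct inductively $f_1,\dots,f_j$ of bounded weight, vanishing on $W$, such that the matrix $\partial f/\partial b$ has rank $j$ at some point of $W$. The case $j=c$ is (1).

Suppose that $f_1,\dots,f_j$ are given, with $0\le j<c$. After renumbering the $b_i$, the minor
\[\Delta=\det\frac{\partial(f_1,\dots,f_j)}{\partial(b_1,\dots,b_j)}\]
is non-zero at some point of $W$ (put $\Delta=1$ if $j=0$). Let $W'\subset W$ be the set of all such points. Near $W'$, the subscheme $Y=\{f_1=\dots=f_j=0\}$ is essentially smooth over $k(X)$, with \'etale coordinates $b_{j+1},\dots,b_c$.

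\emph{Step 1: restriction to $Y$.} Let $Y_0$ be the component of $Y$ through some point of $W'$. We claim that $\ord_{Y_0}s<\mu/2$. This is clear if $j=0$. Otherwise put $k_0=k(b_{j+1},\dots,b_c)$. The function field of $Y_0$ is finite and separable over $k_0(X)$. The ring $\kappa\otimes_{k_0}\ov{k_0}$ is a finite product of fields of transcendence degree $j$ over $\ov{k_0}$. So any point above the generic point of $Y_0$ is a branch of codimension $j$ over $\ov{k_0}$. The order of $s$ there is at least $\ord_{Y_0}s$. As (2) fails, the claim follows.

Thus some derivative $s'=\partial^{(\beta)}s$ with $|\beta|<\mu/2$ is non-zero on $Y_0$. Let $e$ be the minimum of the orders of $s'|_Y$ at the points of $W'$. Then $\mu/2\le e<\infty$.

\emph{Step 2: extraction of roots.} Take a power $q>e$ of $p$, and an integer $a$ with $cq\le ae<(c+1)q$. Write
\[\sigma:=(f_1\cdots f_j)^{q-1}s'^{\,a}=\sum_{\alpha,\beta}x^\alpha b^\beta\,\sigma_{\alpha\beta}^{\,q},\]
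with all exponents in $\{0,\dots,q-1\}$. The local ring at a branch is free over its subring of $q$-th powers, with basis $x^\alpha b^\beta$. So for an ideal $I$ of this ring, $\sigma$ lies in the Frobenius power $I^{[q]}$ if and only if all $\sigma_{\alpha\beta}$ lie in $I$.

At a point of $W'$, with maximal ideal $\m$, we have
\[s'^{\,a}\in(f_1,\dots,f_j)+\m^{cq}\subset(f_1,\dots,f_j)+\m^{[q]}.\]
Hence $\sigma\in\m^{[q]}$, and all $\sigma_{\alpha\beta}$ vanish on $W'$.

Now take a point where the minimum $e$ is attained, and complete $f_1,\dots,f_j$ to a regular system of parameters $(f,y)$. Suppose that all $\sigma_{\alpha\beta}$ lie in $(f)+(y)^{c+1}$. Then $\sigma\in(f)^{[q]}+(y)^{(c+1)q}$, so $s'^{\,a}\in(f)+(y)^{(c+1)q}$. This contradicts $ae<(c+1)q$.

Therefore some $\rho=\eta\,\sigma_{\alpha\beta}$ has the property that the minimal order $r$ of $\rho|_Y$ on $W'$ satisfies $1\le r\le c$. Moreover
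\[\frac{am}{q}\le\frac{(c+1)m}{e}\le2(c+1).\]
So $\rho$ has bounded weight by Lemma \ref{L:root}.

\emph{Step 3: differentiation along $Y$.} For $i>j$ put
\[D_i\rho=\det\frac{\partial(f_1,\dots,f_j,\rho)}{\partial(b_1,\dots,b_j,b_i)}.\]
This operator increases weights by a bounded amount. On $Y$ it induces $\Delta$ times the partial derivative with respect to the coordinate $b_i$. Since $r\le d<p$, some $D_i$ lowers the minimal order on $W'$ by exactly one. After $r-1$ such steps we get an element $\rho'$ of bounded weight whose restriction to $Y$ has minimal order $1$ on $W'$.

Put $f_{j+1}=\Delta\rho'$. It vanishes on $W'$ and on $W\smallsetminus W'$. The Jacobian matrix of $f_1,\dots,f_{j+1}$ has rank $j+1$ at some point of $W'$. This completes the induction.
\end{proof}

\section{A Hecke operator vanishing along the non-ordinary divisor}\label{S3}

\subsection{The operator}

Let $V$ be a branch, and let $B$ be any smooth variety with function field $\kappa$. Let $V_U\subset B(F)$ be the fiber of $\V\to\ov X$ over $x_U$. Consider the function
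\[a=\mathbf 1_{V_0}-\sum_{\dim U=1}\mathbf 1_{V_U}:\ B(F)\longrightarrow\F_p.\]
It is invariant under $\mathrm{Gal}(F/k(X))$. Its support is finite and lies over the generic point of $B$. So the Galois orbits in the support form a finite set of branches $W=\{W_i\}$, with coefficients $a_i\in\F_p^\times$. These do not depend on $B$.

\begin{proposition}\label{P:hecke}
\begin{enumerate}
\item The set $W$ is non-empty.
\item We have $\lambda(W)\le p^{g^2+2g}\lambda(V)$.
\item Let $O$ be as in Lemma \ref{L:special}, and let $y$ be a point of $B$ with values in the residue field of $O$. Then the sum of $a(z)$ over the points $z$ reducing to $y$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We show that $V_0$ and $V_U$ are disjoint when $\dim U=1$. The group $\GL_g(\Q_p)$ acts on the maximal ideals of $\J^{pf}\otimes\kappa$, and $\GL_g(\Z_p)$ is transitive on those above $V$. The lattices $\Lambda_0$ and $\Lambda_U$ have different indices in $\Z_p^g$. So if $V_0$ meets $V_U$, some maximal ideal $\mathfrak n$ above $V$ is fixed by an element $\gamma$ with $\det\gamma\notin\Z_p^\times$.

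Take $u\in\kappa\smallsetminus k$. The minimal polynomial of $u$ modulo $\mathfrak n$ over $\J^{pf}$ is fixed by $\gamma$. By Lemma \ref{L:fixed} it has coefficients in $k$. This is absurd, since $\kappa$ embeds in the residue field of $\mathfrak n$.

(2) Let $0\ne s\in R_m\otimes\kappa$ have order $\ge\mu$ at $V$. Replacing $s$ by a power, we may assume that $m=(p-1)m_1$. Then $t=s\,\theta_0^m/h^{wm_1}$ is regular on $X^{\rm ord}_\kappa$, with poles of order $\le wm_1$ along $H$. Form the product of the $x_U^*t$ over all $U$. There are $1+\nu\le p^g$ factors. The product is non-zero and Galois invariant, so it is a regular function on $X^{\rm ord}_\kappa$. It has order $\ge\mu$ at every point of $W$. By Lemma \ref{L:special}(2), its poles along $H$ have order at most $p^{g^2+2g}wm_1$. Multiplying it by $(h^w/\theta_0^{p-1})^{p^{g^2+2g}m_1}$ gives an element of weight $\le p^{g^2+2g}m$.

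(3) The scheme $\V$ is flat and quasi-finite over the local ring of $X$ at a generic point of $H$. The ring $O$ is strictly henselian. So the number of points of $V_U$ reducing to $y$ is the length at $y$ of the fiber of $\V$ over $\bar x_U$. By Lemma \ref{L:special}(1), this number depends only on the image of $U$ in $\F_p^g/U_0$. The terms $U=0$ and $U=U_0$ cancel. Every line of $\F_p^g/U_0$ is the image of exactly $p$ lines, so the remaining terms sum to zero in $\F_p$.
\end{proof}

\subsection{Residues}

Let $\W=\bigcup_i\W_i\subset\ov X\times B$ be the reduced closure of $W$. It has pure dimension $d$. Let $\omega_\W$ be its dualizing sheaf. At the generic points this is the sheaf of $d$-forms. Define a rational homomorphism
\[\xi:\mathrm{pr}_1^*K(H)\longrightarrow\omega_\W\]
by taking $a_i$ times the pullback of forms on $\W_i$. It is non-zero on every $\W_i$, since $\W_i\to\ov X$ is generically \'etale.

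\begin{proposition}\label{P:residue}
The homomorphism $\xi$ is regular on $\W$.
\end{proposition}

\begin{proof}
The sheaf $\omega_\W$ satisfies Serre's condition $S_2$. So it suffices to consider a point $y\in\W$ of codimension one.

Suppose that $y$ does not lie over a generic point of $H$. By Lemma \ref{L:canonical}, near $y$ the map $\xi$ takes values in the regular forms on the normalization of $\W$. These form a subsheaf of $\omega_\W$.

Suppose that $y$ lies over a generic point of $H$. Let $\OO$ be the strict henselization of $X$ there. This is a discrete valuation ring with uniformizer $h$. The local ring $S$ of $\W\times_{\ov X}\OO$ at a point above $y$ is finite and flat over $\OO$, and its relative dualizing module is $\mathrm{Hom}_\OO(S,\OO)$. For an \'etale map, the pullback of forms corresponds to the trace. So the restriction of $\xi$ to $\mathrm{pr}_1^*K$ corresponds to the functional
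\[u\longmapsto\sum_za(z)\,u(z),\]
where $z$ runs over the geometric points of the generic fiber of $S$. These are exactly the points of the support of $a$ which have a given reduction. By Proposition \ref{P:hecke}(3), the functional takes values in $h\OO$. So $\xi$ is regular on $\mathrm{pr}_1^*K(H)$ at $y$.
\end{proof}

\subsection{An obstruction to equations of bounded weight}

We now enlarge the lower bound on $p$, so that
\[p-1>d\,w\,w_1.\]
This is possible because $w$ and $w_1$ depend only on $g$. Call a branch \emph{admissible} if either $c<d$, or $c=d$ and $\kappa$ is the function field of a ruled variety.

\begin{proposition}\label{P:obstruction}
If $V$ is admissible, then alternative (1) of Proposition \ref{P:alternative} does not hold for the associated set $W$.
\end{proposition}

\begin{proof}
Suppose that $f_1,\dots,f_c$ vanish on $W$ and generate the maximal ideal at $W_1$. We view them as sections of $\omega^{ww_1}$ on $\ov X_\kappa$, or on $X^*_\kappa$.

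\emph{Case $c<d$.} Pass to the generic fiber over $B$, and trivialize $\Omega^c_{\kappa/k}$. Then $\xi$ becomes a global section of $\mathcal Ext^c(\OO_{\W_\kappa},\OO(-H))$ on $\ov X_\kappa$. The Koszul complex of $f_1,\dots,f_c$ maps to $\OO_{\W_\kappa}$. Dualizing, we get a homomorphism
\[\mathcal Ext^c(\OO_{\W_\kappa},\OO(-H))\longrightarrow\omega^{cww_1}(-H)\otimes\OO/(f_1,\dots,f_c),\]
which is an isomorphism at the point $W_1$. So $\xi$ gives a non-zero section of $\omega^{cww_1-(p-1)}$ on $\W_{1,\kappa}$. The exponent is negative. But $\W_{1,\kappa}$ is an integral projective scheme of dimension $d-c>0$ which meets $X_\kappa$, and $\omega$ is ample on $X^*$. This is a contradiction.

\emph{Case $c=d$.} Take $B=B_0\times\PP^1$ with $B_0$ smooth, so that $H^0(B,\omega_B)=0$. The morphism $\W\to B$ is proper and generically finite, and has a trace map $\mathrm{pr}_{2*}\omega_\W\to\omega_B$. By Proposition \ref{P:residue} and $\kappa$-linearity,
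\begin{equation}\label{trace}
\sum_i\Tr_{k(W_i)/\kappa}\big(\xi(\alpha)|_{W_i}\big)=0\qquad\text{for all }\alpha\in H^0(\ov X_\kappa,K(H)).
\end{equation}
Here $\Tr$ is the trace of duality theory, which is non-zero for every finite field extension, separable or not. We will find $\alpha$ with any prescribed value at $W_1$ and vanishing at the other $W_i$. This contradicts \eqref{trace}.

Let $q$ be a large power of $p$. On $X^*_\kappa$ consider the Koszul complex of $f_1^q,\dots,f_d^q$, placed in degrees $\le0$ and tensored with $\pi_*K\otimes\omega^{q(p-1)}$. Its terms are sums of sheaves $\pi_*K\otimes\omega^j$ with $j\ge q$. By Serre vanishing they have no higher cohomology. So $H^0(\ov X_\kappa,K(qH))$ surjects onto the hypercohomology $\mathbb H^0$ of the complex.

The point $W_1$ is isolated in the common zero locus of the $f_j$. So the complex is the direct sum of the skyscraper sheaf $K(qH)/\m_{W_1}^{[q]}$ and of a complex supported elsewhere. Hence there is $\beta\in H^0(\ov X_\kappa,K(qH))$ which has any prescribed class modulo $\m_{W_1}^{[q]}$, and which is zero modulo $\m_{W_i}^{[q]}$ for $i\ne1$.

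Finally, the Cartier operator of $\ov X\times B$ induces a surjective $q^{-1}$-linear map of sheaves $K(qH)\to K(H)$ on $\ov X_\kappa$. It takes $\m_{W_i}^{[q]}K(qH)$ into $\m_{W_i}K(H)$. The image of a suitable $\beta$ is the required $\alpha$.
\end{proof}

\section{Degrees of irrationality}\label{S4}

\subsection{The special fiber}

Put $P=2p^{g^2+2g}$.

\begin{theorem}\label{T:mult}
Every admissible branch $V$ of codimension $c$ satisfies $\lambda(V)\ge P^{-c}$.
\end{theorem}

\begin{proof}
We use induction on $c$, for all algebraically closed fields $k$ of characteristic $p$ at once. Suppose that $\lambda(V)<P^{-c}$. By Proposition \ref{P:hecke}, the set $W$ is non-empty, and there is a non-zero $s\in R_m\otimes\kappa$ of order $\ge\mu$ on $W$, with $2m/\mu<P^{1-c}\le1$. Apply Proposition \ref{P:alternative}. Alternative (1) is excluded by Proposition \ref{P:obstruction}. So there is a branch $V'$ of codimension $j$, with $1\le j<c$ and $\lambda(V')<P^{1-c}\le P^{-j}$. This is impossible for $c=1$. For $c>1$ it contradicts the induction hypothesis, since $V'$ is admissible.
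\end{proof}

\begin{theorem}\label{T:p}
There is $C=C(g)$ such that the following holds whenever $p>C$ and $p\nmid N$. Let $E/k(X)$ be finite and separable. Let $\kappa\subset E$ be the function field of a ruled variety of dimension $d$ over $k$. Then
\[[E:\kappa]\ \ge\ p^{-C}\,|\Sp_{2g}(\Z/N)|.\]
\end{theorem}

\begin{proof}
The kernel of $k(X)\otimes\kappa\to E$ is an admissible branch $V$ of codimension $d$. By Lemma \ref{L:count} and Theorem \ref{T:mult},
\[[E:\kappa]\ge[k(V):\kappa]\ge P^{-d^2}(L^d)=P^{-d^2}w^d\,v_g\,|\Sp_{2g}(\Z/N)|.\qedhere\]
\end{proof}

\subsection{The generic fiber}

We use the ruled residue theorem \cite{Oh}. For a valuation on a simple transcendental extension $K_0(t)$ of a field $K_0$, it states that the extension of residue fields is either algebraic, or simple transcendental over a finite extension.

\begin{theorem}\label{T:zero}
Let $C$ be as above, and let $p>C$ be a prime not dividing $N$.
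\begin{enumerate}
\item Let $Y\dashrightarrow\A_{g,N}$ be a dominant, generically finite map of complex varieties, of degree prime to $p$. Then every dominant rational map from $Y$ to a ruled variety of dimension $d$ has degree at least $p^{-C}|\Sp_{2g}(\Z/N)|$.
\item For $\Gamma\supset\Gamma(N)$ as in the introduction, every dominant rational map from $\A_\Gamma$ to a ruled variety of dimension $d$ has degree at least $p^{-C}\vol(\Gamma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Choose an isomorphism $\C\simeq\C_p$, and let $k=\ov\F_p$. The smooth integral model of $\A_{g,N}$ has irreducible special fiber $X$. So it defines a valuation of $\C(\A_{g,N})$ with residue field $k(X)$. The local degrees of its extensions to $\C(Y)$ add up to an integer prime to $p$. Choose an extension whose local degree is prime to $p$. Its residue field $E$ has degree prime to $p$ over $k(X)$, so it is separable over $k(X)$.

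Let $K_0(t)\subset\C(Y)$ be the function field of the ruled variety, and let $\kappa\subset E$ be its residue field. Then $[E:\kappa]\le[\C(Y):K_0(t)]$. In particular $\kappa$ has transcendence degree $d$ over $k$, while the residue field of $K_0$ has transcendence degree at most $d-1$. By the ruled residue theorem, $\kappa$ is the function field of a ruled variety. Now apply Theorem \ref{T:p}.

(2) Compose with the map $\A_{g,N}\to\A_\Gamma$, which has degree at most $[\Gamma:\Gamma(N)]$, and apply (1) with $Y=\A_{g,N}$.
\end{proof}

\subsection{Principal and parahoric levels}\label{examples}

The least prime $p>C$ not dividing $N$ is $O(\log N)$. If $N$ is a prime power, it is bounded in terms of $g$. For $\Gamma\subset\Sp_{2g}(\Z)$ we also have $\irr(\A_\Gamma)\le\irr(\A_g)\vol(\Gamma)$. So Theorem \ref{T:zero} gives the following estimates, with constants depending only on $g$.

\medskip
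\textbf{(1) Arbitrary level.} We have $\irr(\A_\Gamma)\gg\vol(\Gamma)/(\log N)^C$. If $N$ is a prime power and $\Gamma\subset\Sp_{2g}(\Z)$, then $\irr(\A_\Gamma)\asymp[\Sp_{2g}(\Z):\Gamma]$.

\medskip
\textbf{(2) Principal level.} Since $|\Sp_{2g}(\Z/N)|\asymp N^{2g^2+g}$, we get
\[\frac{N^{2g^2+g}}{(\log N)^C}\ \ll\ \irr(\A_{g,N})\ \ll\ N^{2g^2+g}.\]
The logarithmic factor can be omitted for prime powers.

\medskip
\textbf{(3) Parahoric level inside the hyperspecial one.} Let $\ell$ be a prime. Let $\Gamma$ be the preimage of a parabolic subgroup of $\Sp_{2g}(\F_\ell)$ whose unipotent radical has dimension $u$. Then $\irr(\A_\Gamma)\asymp\ell^u$. The exponent is $2g-1$ for Klingen level, $g(g+1)/2$ for Siegel level, and $g^2$ for Iwahori level.

\medskip
\textbf{(4) Other maximal parahoric levels.} Consider the moduli space of abelian varieties with a polarization of type $(1,\dots,1,\ell,\dots,\ell)$, where $\ell$ occurs $r$ times. The parahoric subgroup at $\ell$ has reductive quotient $\Sp_{2r}\times\Sp_{2g-2r}$, so $\vol(\Gamma)\asymp\ell^{2r(g-r)}$. The degree of irrationality of this moduli space is therefore $\gg\ell^{2r(g-r)}$.

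\end{document}
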